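\documentclass[a4paper,11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\p}{\partial}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Bs}{\mathop{\rm Bs}\nolimits}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\noindent
{\LARGE\bf Differential constraints for Burgers system\\ and forms with vanishing Hessian in six variables\par}

\vspace{5mm}\par\noindent\hspace*{5mm}\parbox{0.92\textwidth}{\small
We classify the homogeneous polynomials of arbitrary degree in six variables whose Hessian determinant vanishes identically.
This is the case following the five-variable one, which Gordan and Noether settled in 1876.
Apart from cones, there are just two families.
The classification extends to forms of Hessian rank at most five in any number of variables.
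The kernel of the Hessian matrix is treated as a stationary solution of the inviscid Burgers system
that obeys additional differential constraints.
By the same method we prove that every homogeneous quasi-translation in dimension five has a linear invariant,
which closes a case left open by Gordan and Noether and by de Bondt.
\par\vspace{5mm}}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Let $f$ be a form, i.e., a homogeneous polynomial, in $n$ complex variables, and let $\Hs=(f_{x_ix_j})$ be its Hessian matrix.
The equation
\begin{gather}\label{eq:Hesse}
\det\Hs=0
\end{gather}
holds if $f$ is a \emph{cone}, that is, if a linear change of variables makes $f$ independent of one of them.
Hesse claimed the converse~\cite{hesse}.
Gordan and Noether~\cite{GN} proved it for $n\leqslant4$ and disproved it for $n\geqslant5$.
They also showed that for $n=5$ each solution of~\eqref{eq:Hesse} that is not a cone belongs, in suitable linear coordinates, to
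\[
\CC[x_1,\,x_2,\,a_3x_3+a_4x_4+a_5x_5],
\]
where the $a_i$ are forms of the same degree in $(x_1,x_2)$.

These theorems have been reproved and interpreted many times; see \cite{BE,BFP,GaRe,lossen} and \cite[Chapter~7]{russo}.
Series of examples in more variables were constructed and studied in \cite{CRS,GN,GRS}.
Cubic solutions in up to seven variables were classified in~\cite{GoRu}, following Perazzo~\cite{perazzo}.
For forms of arbitrary degree, the strongest classification known to us is due to de Bondt~\cite{dBrank}.
It covers Hessian rank at most four in any number of variables.
To the best of our knowledge, the solutions of~\eqref{eq:Hesse} with $n=6$ have not been classified.

Gordan and Noether associated with each solution of~\eqref{eq:Hesse} a polynomial vector field~$H$ satisfying
\begin{gather}\label{eq:Burgers}
(H\cdot\nabla)H=0.
\end{gather}
This is the stationary inviscid Burgers system.
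In algebra, the corresponding map $x\mapsto x+H(x)$ is called a \emph{quasi-translation}.
The components of a homogeneous solution of~\eqref{eq:Burgers} are linearly dependent if $n\leqslant4$~\cite{GN},
and they need not be so if $n=6$~\cite{dB06}.
For $n=5$, Gordan and Noether found a necessary form of a possible exception but did not exclude it.
De Bondt~\cite{dB18} derived further restrictions, including the bound $\deg H\geqslant15$, and left the question open.

Our approach has a parallel in the study of the two-dimensional Burgers system by Kontogiorgis, Popovych and Sophocleous~\cite{KPS}.
They overdetermine this system with first-order differential constraints, such as incompressibility or the existence of a potential.
Under incompressibility, a differential consequence makes the velocity gradient degenerate.
They rewrite the system in terms of the resulting functional dependence,
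and further differentiations show that the level curves of the velocity are straight.
(For constant-pressure flows in three dimensions see~\cite{ovs}, and for polynomial maps with nilpotent Jacobian matrix in that dimension see~\cite{WY}.)

In the present paper, we consider similar constraints for the system~\eqref{eq:Burgers}.
For a field arising from~\eqref{eq:Hesse}, constraints of both kinds hold at once.
Incompressibility makes a reduced velocity gradient nilpotent, and the potential~$f$ makes it self-adjoint.
Together they force certain level sets to be linear.
We obtain that a form in six variables satisfies~\eqref{eq:Hesse} if and only if it is a cone
or belongs, in suitable linear coordinates, to one of the algebras
\[
\CC\Big[x_1,\,x_2,\,\sum_{i=3}^6a_ix_i,\,\sum_{i=3}^6b_ix_i\Big],\qquad
\CC\Big[x_1,\,x_2,\,x_3,\,\sum_{i=4}^6h_i(p,q)x_i\Big].
\]
Here $(a_i)$, $(b_i)$ and $(h_i)$ are tuples of binary forms, of a common degree within each tuple.
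The forms $a_i$ and $b_i$ depend on $(x_1,x_2)$, and $p$ and $q$ are forms of the same degree in $(x_1,x_2,x_3)$.
Constructions of this kind go back to~\cite{GN}. The new assertion is that there are no other solutions.

General properties of polynomial solutions of~\eqref{eq:Burgers} are collected in Section~\ref{sec:Burgers}.
In Section~\ref{sec:Five} we use them to answer the question on quasi-translations in dimension five (Theorem~\ref{thm:Five}).
The constraints induced by~\eqref{eq:Hesse} are derived and integrated in Section~\ref{sec:Constraints}.
Section~\ref{sec:Six} deals with forms in six variables of Hessian rank five.
The complete classification for Hessian rank at most five is Theorem~\ref{thm:Main} in Section~\ref{sec:Classification}.
The scope of the method is discussed in Section~\ref{sec:Conclusion}.

\section{Polynomial solutions of stationary Burgers system}\label{sec:Burgers}

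We work over~$\CC$.
A dot denotes the pairing of covectors with vectors, $[v]$ is the projective point defined by~$v$, and $\hat X$ is the affine cone over a projective variety~$X$.
Dimensions of projective varieties are projective, whereas linear subspaces of~$\CC^n$ have their usual dimensions.
The tangent space of~$X$ always means the tangent space of~$\hat X$, viewed as a linear subspace.
Local computations are made in analytic neighborhoods of general points, with summation over repeated indices $a$, $b$, $c$.

A vector~$\Psi$ of polynomials is \emph{primitive} if its entries have no common factor.
If it is also homogeneous, then its zero set $\Bs\Psi\subset\PP^{n-1}$ has dimension at most $n-3$.

Let $H$ be a polynomial solution of~\eqref{eq:Burgers}.
The derivation $H\cdot\nabla$ annihilates~$H$, so its flow is $x\mapsto x+tH(x)$.
A polynomial~$P$ is an \emph{invariant} if $H\cdot\nabla P=0$ or, equivalently, $P(x+tH(x))=P(x)$.
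The facts in the next lemma are known \cite{dB06,dB18,GN}, and we include their short proofs.

\begin{lemma}\label{lem:Basic}
Let $H\ne0$ be a polynomial solution of~\eqref{eq:Burgers}.
\begin{enumerate}[\upshape(i)]\itemsep=0ex
\item The Jacobian matrix $JH$ is nilpotent.
\item If $\Psi$ is primitive and $[\Psi]$ is constant along the flow, then the entries of~$\Psi$ are invariants.
\item If $P$ is a homogeneous invariant of positive degree, then $P(H)=0$.
\item If the image of $[H]$ is a curve, then $[H]$ is invariant under translations by the linear span of the values of~$H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The map $x\mapsto x+tH$ has the polynomial inverse $x\mapsto x-tH$, and hence $\det(I+tJH)=1$.

(ii) We have $\Psi(x+tH)=\kappa(t,x)\Psi(x)$, where $\kappa$ is a polynomial because $\Psi$ is primitive.
Reversing the flow shows that $\kappa$ is invertible, so $\kappa=\kappa(0,x)=1$.

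(iii) The coefficient of $t^{\deg P}$ in $P(x+tH)$ is $P(H)$.

(iv) By L\"uroth's theorem, the curve has a birational parameterization $\sigma\mapsto[h(\sigma)]$.
Thus $[H]=[h(p/q)]$, where $p$ and $q$ are coprime polynomials, and they are invariants by~(ii).
For general $\sigma\in\CC$, the polynomial $p-\sigma q$ is square-free,
and $H$ is a nonzero multiple of~$h(\sigma)$ on a dense subset of its zero set.
So $p-\sigma q$ divides $h(\sigma)\cdot\nabla p$ and $h(\sigma)\cdot\nabla q$.
These polynomials have smaller degree and therefore vanish.
The vectors $h(\sigma)$ span the same space as the values of~$H$.
\end{proof}

Now let $H$ be primitive, homogeneous and nonconstant.
Denote by $V\subset\PP^{n-1}$ the closure of the image of~$[H]$, by $W\subset\CC^n$ the linear span of~$\hat V$, and set $k=\dim V$.
Lemma~\ref{lem:Basic}(iii) gives $V\subset\Bs H$, so
\[
1\leqslant k\leqslant n-3.
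\]
Near a general point~$x$ we express the functional dependence of the components of~$H$ as
\[
H=\rho(x)\,U(\tau(x)),\qquad \tau=(\tau_1,\dots,\tau_k),
\]
where $[U(\tau)]$ is a local parameterization of~$V$. Subscripts of~$U$ denote derivatives with respect to the~$\tau_a$.
We attach the following objects to~$x$:
\begin{itemize}\itemsep=0ex
\item the vector $u=H(x)$ and the tangent space $T=\langle U,U_1,\dots,U_k\rangle$ of~$V$ at~$[u]$;
\item the closure~$\Phi$ of the irreducible component through~$[x]$ of the fiber of~$[H]$;
it is a cone with vertex~$[u]$, and $T_x\hat\Phi=\ker{\rm d}\tau$ has dimension $n-k$;
\item the spaces $K=T\cap\ker{\rm d}\tau$ and $E=T+\ker{\rm d}\tau$, for which $u\in K$ and $\dim E=n+1-\dim K$;
\item the endomorphism $\Theta\colon v\mapsto{\rm d}\tau_a(v)U_a$ of $T/\langle u\rangle$, whose kernel is $K/\langle u\rangle$;
\item for each covector~$y$ annihilating~$T$, the symmetric bilinear form~$M_y$ on $T/\langle u\rangle$ with the matrix $(y\cdot U_{ab})$.
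\end{itemize}

\begin{lemma}\label{lem:Theta}
{\upshape(i)} The endomorphism~$\Theta$ is nilpotent. In particular, $\dim K\geqslant2$.

{\upshape(ii)} Let $k=n-3$, and let $\Psi$ be a primitive homogeneous vector of invariants of positive degree.
Then every irreducible subvariety of $\Bs\Psi$ passing through~$[u]$ lies in~$V$.
If $[\Psi]$ is constant on the surface~$\Phi$, then $\Phi\cap\Bs\Psi$ is a nonempty union of lines of~$V$ through~$[u]$.
\end{lemma}

\begin{proof}
(i) The nilpotent matrix $JH$ maps $\CC^n$ into~$T$, annihilates~$u$ and induces $\rho\Theta$ on~$T/\langle u\rangle$.

(ii) By Lemma~\ref{lem:Basic}(iii) and the equality $k=n-3$, the variety~$V$ is an irreducible component of $\Bs\Psi$.
Its general point lies on no other component.
If $[\Psi]$ is constant on~$\Phi$, then $\Psi=\psi\Psi_0$ on~$\hat\Phi$,
where $\Psi_0$ is a constant vector and $\psi$ is a form of positive degree.
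The restriction of~$\psi$ to~$\hat\Phi$ is invariant under translations by~$u$.
Its zero set in~$\Phi$ is thus a curve that is a cone with vertex~$[u]$.
\end{proof}

We will also need two properties of rational maps that assign to a point a hyperplane through it.

\begin{lemma}\label{lem:Hyperplanes}
Let $\eta$ be a primitive homogeneous polynomial covector with $\eta(x)\cdot x=0$,
let $S$ be the closure of the image of~$[\eta]$, and let $[\eta_0]$ be a smooth point of~$S$.
\begin{enumerate}[\upshape(i)]\itemsep=0ex
\item If $\eta(x')\in\CC\eta_0$ and $x'$ is annihilated by the tangent space of~$S$ at~$[\eta_0]$, then $\eta(x')=0$.
\item We have $\dim S\geqslant1$, and if $\dim S=1$, then $S$ is a line.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $\eta(x')\ne0$. Then all derivatives $\p_v\eta(x')$ belong to the above tangent space.
Differentiating the identity $\eta(x)\cdot x=0$ gives $\eta(x')\cdot v=-\p_v\eta(x')\cdot x'=0$ for all~$v$, a contradiction.

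(ii) The identity $\eta(x)\cdot x=0$ excludes constant $[\eta]$.
If $\dim S=1$, then the fiber of~$[\eta]$ over a general point~$[\eta_0]$ is a hypersurface inside the hyperplane~$\eta_0^\perp$, and so it is dense in this hyperplane.
A general point of~$\PP^{n-1}$ lies on $\deg S$ such hyperplanes but in only one fiber. Hence $\deg S=1$.
\end{proof}

\section{Linear invariants in dimension five}\label{sec:Five}

\begin{theorem}\label{thm:Five}
The components of any homogeneous polynomial solution of~\eqref{eq:Burgers} with $n=5$ are linearly dependent over~$\CC$.
In other words, every homogeneous quasi-translation in dimension five has a nonzero linear invariant.
\end{theorem}

\begin{proof}
Suppose that $W=\CC^5$.
By Lemma~\ref{lem:Basic}(ii), we can divide~$H$ by the greatest common divisor of its components and assume it primitive.
Lemma~\ref{lem:Basic}(iv) excludes $k=1$, so $V$ is a surface spanning~$\PP^4$.

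We first repeat the argument of \cite{dB18,GN} showing that $V$ is a cone.
By Lemma~\ref{lem:Theta}(ii) with $\Psi=H$, the set $\Phi\cap\Bs H$ consists of lines of~$V$ through~$[u]$.
A surface with two lines through its general point is a plane or a quadric and does not span~$\PP^4$.
So there is exactly one line $\ell\subset V$ through~$[u]$, and
\begin{gather}\label{eq:Boundary}
\Phi\cap\Bs H=\ell.
\end{gather}
Two general fibers~$\Phi$ are surfaces in~$\PP^4$. They must meet, and they can meet only in~$\Bs H$.
Therefore any two general lines~$\ell$ meet. As these lines are not coplanar, they pass through a common point.
Thus $V$ is a cone over a curve, which is rational by L\"uroth's theorem, and $T$ is constant along each line~$\ell$.

Now we use the constraint $\dim K\geqslant2$. It gives $\dim E\leqslant4$.
Hence the image of~$\hat\Phi$ in the two-dimensional space $\CC^5/T$ is an irreducible cone of dimension at most one.
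It is nonzero because the planes $\PP(T)$ fill at most a threefold.
In other words, the projection from the plane~$\PP(T)$ to~$\PP^1$ is constant on~$\Phi$.

Write the parameter of the line~$\ell$ as $p/q$, with coprime forms $p(x)$ and~$q(x)$.
They are invariants, so they vanish on~$V$.
Fix a general value~$\sigma$ of this parameter, the corresponding $\ell$ and~$T$,
and an irreducible component~$\Sigma$ of the hypersurface $p=\sigma q$ that contains~$V$.
The threefold~$\Sigma$ is swept out by general fibers~$\Phi$ over points of~$\ell$.
The projection from~$\PP(T)$ is constant on each of them.
It is not constant on~$\Sigma$, since it is not constant on~$V$.
Consequently, if we cut~$\Sigma$ by a general hyperplane containing~$\PP(T)$,
then each component of the section other than~$\PP(T)$ is a general fiber~$\Phi$ over a point of~$\ell$.

Take the hyperplane spanned by $\PP(T)$ and a general point $v\in V$.
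Then $v$ lies on such a fiber~$\Phi$.
As $V\subset\Bs H$, the equality~\eqref{eq:Boundary} gives $v\in\ell$, which is absurd.
\end{proof}

In view of~\cite{dB06}, the theorem does not extend to $n=6$.

\section{Differential constraints induced by vanishing Hessian}\label{sec:Constraints}

In this and the next section, $f$ is a form of degree $d\geqslant2$ in $n=6$ variables that is not a cone,
and its Hessian matrix~$\Hs$ has rank five over~$\CC(x)$.
We set $y=\nabla f$.

The image of~$[y]$ is dense in an irreducible hypersurface $R=0$.
Differentiating $R(y)=0$ shows that the nonzero field $\tilde H=(\nabla R)(y)$ spans $\ker\Hs$.
So $\tilde H\cdot\nabla y=0$, and $\tilde H$ satisfies~\eqref{eq:Burgers}.
Let $H$ be the primitive vector proportional to~$\tilde H$.
By Lemma~\ref{lem:Basic}(ii), it also satisfies~\eqref{eq:Burgers}.
It is homogeneous, and it is nonconstant since $f$ is not a cone.
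This construction is due to Gordan and Noether.
We use the notation of Section~\ref{sec:Burgers} for this~$H$, and thus $k\in\{1,2,3\}$.

Euler's identity and $\Hs H=0$ give $y\cdot H=0$. Differentiating this, we get $y\cdot JH=0$.
Therefore $y$ annihilates~$T$, and $x\notin T$ because $y\cdot x=d\,f\ne0$.
Set $M=M_y$. The derivative of the identity $y\cdot U_a=0$ along an arbitrary vector~$v$ is
\begin{gather}\label{eq:Symmetry}
\Hs(U_a,v)=-M_{ab}\,{\rm d}\tau_b(v).
\end{gather}
Since $\ker\Hs=\langle u\rangle$, the form~$M$ is nondegenerate.
For $v,v'\in T$, the equation~\eqref{eq:Symmetry} reads $\Hs(v,v')=-M(v,\Theta v')$.
Hence the nilpotent endomorphism~$\Theta$ is self-adjoint with respect to~$M$.

The spaces~$K$ are tangent to the fibers of the local map $x\mapsto(\tau,\ x\bmod T)$. We call these fibers \emph{leaves}.
The leaf through~$x$ lies in $x+T$, and $f$ is constant on it.
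Complete $\tau$ to coordinates $(\tau,\zeta)$ on the local space of leaves.
Let $w(\tau,\zeta)$ be a point of the leaf $(\tau,\zeta)$, chosen analytically and so that the section~$w$ passes through the given general point.
Then
\[
x=w(\tau,\zeta)+z_aU_a(\tau)+rU(\tau),\qquad f=F(\tau,\zeta)
\]
for some functions $z_a$ and $r$ of~$x$.
The identity ${\rm d}f=y\cdot{\rm d}x$ becomes ${\rm d}F=y\cdot({\rm d}w+z_a{\rm d}U_a)$, and it splits into
\begin{gather}\label{eq:Split}
y\cdot\frac{\p w}{\p\zeta_i}=\frac{\p F}{\p\zeta_i},\qquad
(y\cdot U_{ab})z_a+y\cdot\frac{\p w}{\p\tau_b}=\frac{\p F}{\p\tau_b}.
\end{gather}
Fix a leaf, and let $\lambda$ and~$E$ be the values of $y$ and~$E$ at its point~$w$.
The vectors $\p w/\p\zeta_i$ span $E$ modulo~$T$.
Subtracting from~\eqref{eq:Split} the same equations at~$w$, we obtain that along the leaf
\begin{gather}\label{eq:Leaf}
y-\lambda\in E^\perp,\qquad M_\lambda z+M_{y-\lambda}z+\beta(y-\lambda)=0.
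\end{gather}
Here $z=(z_a)$, the linear map~$\beta$ is constant on the leaf, and $\dim E^\perp=\dim K-1$.

\begin{proposition}\label{pro:Straight}
Let $k\geqslant2$, and let $K=\langle u,\xi\rangle$ be two-dimensional.
Denote by~$\eta$ the primitive homogeneous covector proportional to $\Hs\xi$, and by~$S$ the closure of the image of~$[\eta]$.
Then the following holds at a general point~$x$.
\begin{enumerate}[\upshape(i)]\itemsep=0ex
\item The plane $\PP\langle x,u,\xi\rangle$ lies in~$\Phi$, and $[\eta]$ is constant on it.
The covector~$\eta$ spans~$E^\perp$; in particular, $\eta\cdot x=0$.
\item $M(\xi,\xi)=0$ and $M_\eta(\xi,\cdot)=0$.
\item The space~$K$ is annihilated by the tangent space of~$S$ at~$[\eta]$, and $\PP(K)\subset\Bs\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
The space $K$, and hence the direction of $\Hs\xi\ne0$, depends rationally on~$[x]$. So $\eta$ is well defined.
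The endomorphism~$\Theta$ is a single Jordan block of size $k\geqslant2$.
Thus $\xi=\Theta\xi'$ for some~$\xi'$, and $M(\xi,\xi)=M(\xi',\Theta\xi)=0$.

Along the leaf, \eqref{eq:Leaf} gives $y=\lambda+\mu\eta_0$, where $\eta_0$ spans~$E^\perp$.
The derivative of~$y$ along~$\xi$ is $\Hs\xi\ne0$.
Therefore $[\eta]=[\eta_0]$ on the leaf, and $\mu$ is a coordinate on the leaf modulo translations by~$u$.
Set $A=M_\lambda$, $B=M_{\eta_0}$ and $\beta_0=\beta(\eta_0)$, so that $M=A+\mu B$ and
\begin{gather}\label{eq:Curve}
(A+\mu B)z+\mu\beta_0=0.
\end{gather}
Let primes denote derivatives with respect to~$\mu$. Differentiating~\eqref{eq:Curve} twice, we get $Mz''=-2Bz'$.
The vector~$z'$ spans $\ker\Theta$ at the corresponding point of the leaf, and hence $M(z',z')=0$ identically in~$\mu$.
The derivative of this identity is
\[
0=B(z',z')+2M(z'',z')=-3B(z',z').
\]
So $B(z',z')=0$ and $M(z'',z')=0$.
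Differentiating $B(z',z')=0$ gives $B(z',z'')=0$, and then
\[
M(z'',z'')=-2B(z',z'')=0.
\]
Thus $z'$ and $z''$ span a totally isotropic subspace for a nondegenerate form in dimension $k\leqslant3$.
They are therefore proportional, and the curve $z(\mu)$ is a straight line.
The leaf is an open subset of $w+K$, and (i) follows by homogeneity and analytic continuation.

On the line $w+s\xi$, the gradient~$y$ is polynomial in~$s$.
So $\mu=\mu(s)$ is a nonconstant polynomial, and \eqref{eq:Curve} becomes
\[
sA\xi+s\mu(s)B\xi+\mu(s)\beta_0=0.
\]
The terms of degree $1+\deg\mu$ give $B\xi=0$, which completes~(ii).

We choose $\xi=\xi_a(x)U_a$ locally.
Then $\eta\cdot{\rm d}U=0$ and $\eta\cdot{\rm d}\xi=(\eta\cdot U_{ab})\xi_a{\rm d}\tau_b=0$.
Differentiating $\eta\cdot U=\eta\cdot\xi=0$, we see that all first derivatives of~$\eta$ annihilate~$K$.
At a general point they span the tangent space of~$S$.
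By~(i), each $x'\in K$ satisfies $\eta(x')\in\CC\eta(x)$, so $\eta(x')=0$ by Lemma~\ref{lem:Hyperplanes}(i).
\end{proof}

In this situation, the equation~\eqref{eq:Symmetry} also gives
\begin{gather}\label{eq:Eta}
\eta\cdot v=\kappa\,M\big(\xi,\,{\rm d}\tau_a(v)U_a\big)\quad\mbox{for all}\quad v\in\CC^6,
\end{gather}
where $\kappa$ is a nonzero function of~$x$.

\section{Forms in six variables of Hessian rank five}\label{sec:Six}

\begin{proposition}\label{pro:Six}
Let $f$ be a form in six variables of Hessian rank five that is not a cone.
Then $k\leqslant2$ and $\dim W\in\{3,4\}$.
The restriction of~$f$ to a general coset $x+W$ is a polynomial in $\dim W-2$ linear forms on~$W$.
\end{proposition}

We prove this separately for the three possible values of~$k$.

\subsection{Curves}

Let $k=1$. Since $M\ne0$, the curve~$V$ is not a line, so $\dim W\geqslant3$.
By Lemma~\ref{lem:Basic}(iv), $[H]$ is a nonconstant function on $\PP(\CC^6/W)$, so $\dim W\leqslant4$.
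The two-dimensional space $T\subset W$ is constant on general cosets of~$W$ and is annihilated by~$\nabla f$.
This gives the required form of the restriction of~$f$.

\subsection{Surfaces}

Let $k=2$. The following fact is classical (cf.~\cite{GH}).

\begin{lemma}\label{lem:Tangent}
If the tangent planes $\PP(T)$ fill a variety of dimension at most three,
then all the forms $M_{y'}$, $y'\in T^\perp$, are multiples of~$M$, and $\dim W=4$.
\end{lemma}

\begin{proof}
The tangent space of the union of the spaces~$T$ at a general point $rU+z_aU_a$ is $T+\langle z_aU_{a1},z_aU_{a2}\rangle$.
By the assumption, the vectors $M_{y'}z$ and $Mz$ are linearly dependent for all~$z$.
As $M$ is nondegenerate, $M_{y'}$ is a multiple of~$M$.
Therefore $U_{ab}\equiv m_{ab}\nu\pmod T$, with a vector $\nu(\tau)\notin T$ and a nondegenerate matrix $(m_{ab}(\tau))$.
The symmetry of $U_{abc}$ gives $m_{ab}\nu_c\equiv m_{ac}\nu_b$ modulo $T+\langle\nu\rangle$.
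Contracting with the inverse of~$(m_{ab})$, we get $2\nu_c\equiv\nu_c$.
So the four-dimensional space $T+\langle\nu\rangle$ does not depend on~$\tau$, and it coincides with~$W$.
\end{proof}

\noindent
1.\ $\dim K=3$. We show that this case is impossible.
Here $K=T$, the leaves are open subsets of $x+T$, and $\hat\Phi=E=T+\langle x\rangle$.
On a leaf, $y-\lambda$ is a nonconstant polynomial map of~$z\in\CC^2$ with values in the two-dimensional space~$E^\perp$.
Let $e(z)$ be its homogeneous part of highest degree.
The highest-degree terms of~\eqref{eq:Leaf} give $M_{e(z)}z=0$.

Suppose that the map $y'\mapsto M_{y'}$ is injective on~$E^\perp$.
Then, for general~$z$, its image contains the square of a nonzero linear form vanishing at~$z$.
Three such squares are linearly independent, which contradicts $\dim E^\perp=2$.

So the space $\{y'\in E^\perp\mid M_{y'}=0\}$ is nonzero.
It is the annihilator of $x$, of $H$ and of the first and second derivatives of~$H$.
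Thus it depends rationally on~$[x]$, and it is constant on~$\Phi$.
If it is two-dimensional, we cut it down to a line by requiring that a fixed general vector be annihilated.
Let $\eta$ be the primitive homogeneous covector spanning the resulting line.
Then $\eta\cdot x=0$, and $[\eta]$ is constant on $\Phi\supset\PP(T)$.
Since $\eta$ annihilates $U$, $U_a$ and~$U_{ab}$, all its first derivatives annihilate~$T$.
Lemma~\ref{lem:Hyperplanes}(i) gives $\PP(T)\subset\Bs\eta$.
As $\dim\Bs\eta\leqslant3$, Lemma~\ref{lem:Tangent} gives $\dim W=4$.

The polynomial~$f$ is nonconstant on a general coset of~$W$, since otherwise it would be a cone.
It is constant on the affine hyperplane $x+T$ of this coset, for each general point~$x$ of the coset.
Hyperplanes on which $f$ takes different values are disjoint, and hence parallel.
So $T$ is constant on the coset.
For $v\in W$ this gives $U_{ab}{\rm d}\tau_b(v)\in T$, and thus ${\rm d}\tau(v)=0$ by the nondegeneracy of~$M$.
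Then the four-dimensional space $\ker{\rm d}\tau$ contains the five-dimensional space $W+\langle x\rangle$, a contradiction.

\medskip\par\noindent
2.\ $\dim K=2$. We use $\xi$, $\eta$ and~$S$ from Proposition~\ref{pro:Straight}.

We claim that $K$ is locally constant on~$\Phi$.
Otherwise the lines $\PP(K)\subset\Bs\eta$ fill the plane~$\PP(T)$, and Lemma~\ref{lem:Tangent} applies.
The forms~$M$ at the points of~$\Phi$ are then proportional to each other.
Being nondegenerate, they have only two isotropic directions, so $K$ cannot vary.

We can therefore choose the coordinates $(\tau_1,\tau_2)$ so that $\xi=U_2$.
Proposition~\ref{pro:Straight}(ii), the nondegeneracy of~$M$ and the equation~\eqref{eq:Eta} give
\begin{gather}\label{eq:SurfaceCase}
y\cdot U_{22}=0,\quad y\cdot U_{12}\ne0,\quad \eta\cdot U_{22}=\eta\cdot U_{12}=0,\quad \ker\eta=\ker{\rm d}\tau_1.
\end{gather}
In particular, $U_{12}\notin T$.
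Since $\dim E=5$, the cone~$\hat\Phi$ is not contained in $T+\langle U_{12}\rangle$.
Hence $\ker\eta=T+\langle U_{12},x\rangle$ for general~$x$.

If $v\in\ker{\rm d}\tau$, then $\p_v\eta$ annihilates $T$ and~$U_{12}$, and $\p_v\eta\cdot x=-\eta\cdot v=0$.
So $[\eta]$ is constant on~$\Phi$, and after a local rescaling we can write $\eta=\eta(\tau_1,\tau_2)$.

Consider the derivative $\p\eta/\p\tau_2$.
By~\eqref{eq:SurfaceCase}, it annihilates $U$, $U_1$ and~$U_2$.
Differentiating $\eta\cdot x=0$ along a vector~$v$ with ${\rm d}\tau_1(v)=0$ and ${\rm d}\tau_2(v)=1$,
we see that it also annihilates all points of~$\hat\Phi$ near~$x$.
It thus annihilates~$E$ and is proportional to~$\eta$.
Consequently, $\dim S=1$, and $S$ is a line by Lemma~\ref{lem:Hyperplanes}(ii).
By Proposition~\ref{pro:Straight}(iii), the two-dimensional space~$\hat S$ annihilates~$W$.
The surface~$V$ is not a plane, so $W=\hat S^\perp$ and $\dim W=4$.
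Moreover, ${\rm d}\tau_1$ vanishes on~$W$ by~\eqref{eq:SurfaceCase}.

Restrict $H$ to a general coset of~$W$. As $H$ takes values in~$W$, we obtain a polynomial solution of~\eqref{eq:Burgers} on~$\CC^4$.
The function~$\tau_1$ is locally constant on the coset, whereas $\tau_2$ is not, since $T\ne K$.
So the directions of this solution form a curve, whose linear span contains~$U_{22}$.
Lemma~\ref{lem:Basic}(iv) gives $U_{22}\in\ker{\rm d}\tau$.
By~\eqref{eq:SurfaceCase}, the restriction of~$y$ to~$W$ is nonzero, so its kernel is~$T$, and it annihilates~$U_{22}$.
Hence
\[
U_{22}\in T\cap\ker{\rm d}\tau=K=\langle U,U_2\rangle.
\]
This means that $K$ does not depend on~$\tau_2$.
Therefore, the two-dimensional subspace $K\subset W$ is constant on general cosets of~$W$.
It is annihilated by~$\nabla f$, which proves Proposition~\ref{pro:Six} for $k=2$.

\subsection{Threefolds}

Let $k=3$. We derive a contradiction.
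The space $\ker{\rm d}\tau$ is three-dimensional and contains $x\notin T$, so $\dim K=2$.
By Proposition~\ref{pro:Straight}, the surface~$\Phi$ is the plane $\PP\langle x,u,\xi\rangle$, and it meets $\PP(T)$ in the line $\ell=\PP(K)$.
The entries of~$\eta$ are invariants of positive degree by Lemmas~\ref{lem:Basic}(ii) and~\ref{lem:Hyperplanes}(ii).
Lemma~\ref{lem:Theta}(ii) then shows that $\Phi\cap\Bs\eta$ is a nonempty union of lines of~$V$ through~$[u]$.
Such lines lie in~$\PP(T)$, and hence
\begin{gather}\label{eq:ThreefoldBoundary}
\Phi\cap\Bs\eta=\ell\subset V.
\end{gather}
Note also that \emph{$V$ contains no plane through~$[u]$}.
Indeed, such a plane would give a two-dimensional totally isotropic subspace for the nondegenerate form~$M$ in dimension three.

Both $[\eta]$ and~$K$ are constant on~$\Phi$.
So we can locally assume that $\eta=\eta(\tau)$ and $\xi=\xi_a(\tau)U_a$. Set $\mathrm D=\xi_a\p/\p\tau_a$.
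The covector $\mathrm D\eta$ annihilates~$T$ because $M_\eta(\xi,\cdot)=0$.
For a vector~$v$ with ${\rm d}\tau_a(v)=\xi_a$, the equation~\eqref{eq:Eta} gives
\[
\mathrm D\eta\cdot x=-\eta\cdot v=-\kappa M(\xi,\xi)=0.
\]
Since $T+\langle x\rangle$ is a hyperplane, $\mathrm D\eta$ is proportional to~$\eta$. Thus $\dim S\leqslant2$.
If $\dim S=1$, then Lemma~\ref{lem:Hyperplanes}(ii) and Proposition~\ref{pro:Straight}(iii) give $V=\PP^3$, contrary to $M\ne0$.
So $\dim S=2$.

Let $\Sigma$ be the closure of the component through~$[x]$ of the fiber of~$[\eta]$.
It is a threefold, swept out near~$[x]$ by the planes~$\Phi$ over an integral curve of~$\mathrm D$.
The corresponding lines~$\ell$ lie in~$V$.
By Proposition~\ref{pro:Straight}(iii), they also lie in the plane annihilated by the tangent space of~$S$ at~$[\eta]$.
As this plane is not contained in~$V$, all these lines coincide.
Therefore $\Sigma$ is a cone with vertex~$\ell$.

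On $\hat\Sigma$, the polynomial covector~$\eta$ equals $\psi\eta_0$, where $\eta_0$ is constant and $\psi$ is a form of positive degree.
By~\eqref{eq:ThreefoldBoundary}, the restriction of~$\psi$ to each of the above planes~$\Phi$ is a power of a linear form vanishing on~$\ell$.
Hence the restriction of~$\psi$ to~$\hat\Sigma$ is invariant under translations by~$K$.
The zero set of~$\psi$ in~$\Sigma$ is a surface, so it contains a point outside~$\ell$.
It then contains the plane spanned by this point and~$\ell$.
This plane lies in $\Bs\eta$ and passes through~$[u]$, so it lies in~$V$ by Lemma~\ref{lem:Theta}(ii).
This contradiction excludes $k=3$ and completes the proof of Proposition~\ref{pro:Six}.

\section{Classification of forms of Hessian rank at most five}\label{sec:Classification}

\begin{theorem}\label{thm:Main}
Let $f$ be a complex form in $n\geqslant6$ variables.
Its Hessian matrix has rank at most five if and only if, after an invertible linear change of variables, one of the following holds.
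\begin{enumerate}[\upshape(a)]\itemsep=0ex
\item $f\in\CC[x_1,\dots,x_5]$.
\item $f\in\CC[x_1,x_2,Q_1,Q_2]$, where $Q_j=\sum_{i=3}^na_{ji}(x_1,x_2)x_i$
and, for each $j\in\{1,2\}$, the $a_{ji}$ are forms of the same degree.
\item $f\in\CC[x_1,x_2,x_3,Q]$, where $Q=\sum_{i=4}^nh_i(p,q)x_i$,
the $h_i$ are binary forms of the same degree, and $p,q\in\CC[x_1,x_2,x_3]$ are forms of the same degree.
\end{enumerate}
\end{theorem}

\begin{proof}
The Hessian rank equals the transcendence degree of the field generated by the first derivatives of~$f$.
In case~(b), the derivatives with respect to $x_3,\dots,x_n$ lie in a field generated by $x_1/x_2$ and two more elements.
In case~(c), those with respect to $x_4,\dots,x_n$ lie in a field generated by $p/q$ and one more element.
This proves the ``if'' part.

For the converse we can assume that $d=\deg f\geqslant2$.
We show that there is a subspace $W\subset\CC^n$ with one of the following properties, where $\nabla_Wf$ denotes the restriction of~$\nabla f$ to~$W$:
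\begin{enumerate}[(A)]\itemsep=0ex
\item $W$ has codimension five, and $\nabla_Wf=0$;
\item $W$ has codimension two, and the values of $\nabla_Wf$ on a general coset of~$W$ span a space of dimension at most two;
\item $W$ has codimension three, the analogous span has dimension at most one, and the image of $[\nabla_Wf]$ is a curve.
\end{enumerate}

\noindent
1.\ \emph{Rank five.}
Let $Z$ be the closure of the image of~$[\nabla f]$, so $\dim Z=4$.
Let $W=W(f)$ be the span of the kernels of~$\Hs$ at general points, and let $c$ be its codimension.
These kernels are the annihilators of the tangent spaces of~$Z$.
Hence $W^\perp$ is the vertex space of~$Z$, i.e., the space of translations preserving~$\hat Z$.
If $Z$ is linear, then (A) holds. Suppose that it is not.

For $n=6$, Proposition~\ref{pro:Six} shows that $c\in\{2,3\}$ and that the above span has dimension at most $4-c$.

For $n>6$ we use general linear sections; for the behavior of vertices under such sections cf.~\cite{dBrank}.
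Let $L\subset\CC^n$ be a general six-dimensional subspace.
The form $f|_L$ has Hessian rank five, and the corresponding variety~$Z_L$ is the projection of~$Z$ from~$\PP(L^\perp)$.
The center of projection does not meet~$Z$, and the map $Z\to Z_L$ is finite and birational.
So $Z_L$ is a nonlinear hypersurface.

The vertex space of~$Z$ maps injectively into that of~$Z_L$.
Conversely, let $a$ be a vertex point of~$Z_L$.
Through a general point of~$Z$ there passes a curve that is mapped birationally onto a line through~$a$.
This curve has degree one, and it meets the finite fiber over~$a$.
Thus one point of this fiber is joined to the general point of~$Z$ by a line in~$Z$, and so it is a vertex point of~$Z$.
Therefore, the two vertex spaces are isomorphic. It follows that $W(f|_L)=W\cap L$ and $c\in\{2,3\}$.

Suppose that the values of $\nabla_Wf$ at $5-c$ general points of a general coset of~$W$ are linearly independent.
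Let $L$ be spanned by these points, two general vectors of~$W$ and $c-1$ general vectors of~$\CC^n$.
The above values remain independent after restriction to $W\cap L$.
For $c=3$ this is ensured by the two general vectors of~$W$.
For $c=2$ we use in addition the difference of the first two points, which is not annihilated by the first value.
The configurations consisting of a subspace~$L$ transversal to~$W$ and $5-c$ points of one coset of $W\cap L$ in~$L$ form an irreducible variety,
and independence is an open condition on it.
So it holds for a general configuration, which contradicts Proposition~\ref{pro:Six} for~$f|_L$.

Thus, for any $n\geqslant6$, the span has dimension at most $4-c$.
If $c=3$, then $Z$ is a cone with three-dimensional vertex space over the closure of the image of $[\nabla_Wf]$, and so this image is a curve.
We have obtained (B) or~(C).

\medskip\par\noindent
2.\ \emph{Rank $r<5$.}
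Set $g=f+l_1^d+\dots+l_{5-r}^d$ with general linear forms~$l_i$.
At a general point, the $l_i$ are linearly independent modulo the row space of~$\Hs$.
Hence the kernel of the Hessian matrix of~$g$ is $\ker\Hs\cap\bigcap_i\ker l_i$.
So $g$ has Hessian rank five, and all the $l_i$ vanish on $W=W(g)$.
Then $\nabla_Wf=\nabla_Wg$, and $f$ inherits property (A), (B) or~(C) from~$g$.

\medskip\par\noindent
3.\ \emph{Normal forms.}
Choose coordinates with $W=\{x_1=\dots=x_c=0\}$. Property~(A) gives case~(a).
In the other cases, set $\mathcal R=\CC[x_1,\dots,x_c]$, and let $\mathcal F$ be its field of fractions.
Regard $\nabla_Wf$ as a polynomial in $x_{c+1},\dots,x_n$ whose coefficients are linear forms in these variables over~$\mathcal R$.
The $\mathcal F$-span of these coefficients has dimension $e\leqslant4-c$, and $f$ is a polynomial over~$\mathcal F$ in elements of this span.

Let $N$ be the graded $\mathcal R$-module of those elements of the span that are defined over~$\mathcal R$.
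It is the kernel of a homomorphism of free modules.
For $c=2$ it is free by Hilbert's syzygy theorem. For $c=3$ it has rank one and is generated by a primitive vector.
Let $Q_1,\dots,Q_e$ be a homogeneous basis of~$N$.

Take any irreducible $\pi\in\mathcal R$.
If a combination $\sum b_jQ_j$ with $b_j\in\mathcal R$ is divisible by~$\pi$, then the quotient belongs to~$N$, and so $\pi$ divides all the~$b_j$.
Thus the linear forms~$Q_j$ are linearly, and hence algebraically, independent modulo~$\pi$.
It follows that $\pi$ cannot occur in a denominator of the expression for~$f$ in terms of the~$Q_j$.
Therefore $f\in\mathcal R[Q_1,\dots,Q_e]$.

For $c=2$ this is case~(b).
For $c=3$, the primitive vector of coefficients of~$Q_1$ is proportional to $\nabla_Wf$, so its directions form a curve.
By L\"uroth's theorem, this vector is $(h_i(p,q))$ for coprime forms $p,q\in\mathcal R$ of the same degree
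and coprime binary forms~$h_i$ of the same degree. This is case~(c).
\end{proof}

\begin{corollary}
A form in six variables satisfies the equation~\eqref{eq:Hesse} if and only if it is a cone
or is linearly equivalent to a form from case~{\rm(b)} or~{\rm(c)} of Theorem~\ref{thm:Main} with $n=6$.
In suitable linear coordinates, the four derivatives $f_{x_3},\dots,f_{x_6}$ of any such form are algebraically dependent.
\end{corollary}

\begin{corollary}
If the closure of the image of the polar map $[\nabla f]$ of a form in six variables is a hypersurface in~$\PP^5$,
then this hypersurface is a cone whose vertex contains a line.
Its dual variety has dimension at most two and lies in a~$\PP^3$.
\end{corollary}

\begin{proof}
This is clear for a hyperplane.
Otherwise the dual variety is~$V$, the vertex space is~$W^\perp$, and Proposition~\ref{pro:Six} applies.
\end{proof}

\section{Conclusion}\label{sec:Conclusion}

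We have solved the equation~\eqref{eq:Hesse} for forms in six variables,
extended the classification of forms by Hessian rank from four to five,
and settled the existence of linear invariants for homogeneous quasi-translations in dimension five.

The common tool is the reduced velocity gradient~$\Theta$.
Its nilpotency places each general fiber of~$[H]$ in dimension five inside a hyperplane tangent to~$V$.
This excludes the case that remained in \cite{dB18,GN}.
In the presence of the potential~$f$, the endomorphism~$\Theta$ is also self-adjoint, and the leaves become linear.
Polynomiality then yields the family of hyperplanes~$\eta$.
Its base locus has codimension at least two and has to contain the spaces~$\PP(K)$, which restricts~$V$ severely.

The equations \eqref{eq:Symmetry} and~\eqref{eq:Leaf} hold for Hessian corank one in any number of variables.
The proof of Proposition~\ref{pro:Straight}, however, uses that a nondegenerate form in dimension at most three has no totally isotropic subspace of dimension two.
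For $n=7$ the bound on~$k$ becomes four, and this argument no longer excludes curved leaves.
The classification in seven variables thus requires an additional idea and is not claimed here.

\end{document}
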